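# A Lusztig character formula for affine Lie algebras, at roots of unity and in large characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the characters of the simple highest weight modules of an untwisted quantum affine algebra at a root of unity of order $\ell$ prime to $6h^\vee$, for every integral highest weight whose shifted level is prime to $\ell$. The answer is given by double affine analogues of the periodic Kazhdan–Lusztig polynomials, and these have nonnegative coefficients. We then transfer the formula to the affine Lie algebra in large characteristic $p$. For a fixed dominant weight it holds in all degrees below $p$, and in any fixed range of degrees it holds for all noncritical weights. As an application we disprove a conjecture of W. Wang on Weyl modules.

## 1. Introduction

Let $\mathfrak g$ be an untwisted affine Kac–Moody algebra and $\lambda$ an integral weight. Let $L_p(\lambda)$ be the simple weight-graded $\mathfrak g$-module of highest weight $\lambda$ in characteristic $p$, denoted $\mathfrak l(\lambda)$ by Arakawa and Wang [AW]. Let $L_\zeta(\lambda)$ be the corresponding module for the quantum group generated by $E_i,F_i,K_i^{\pm1}$ at a root of unity $\zeta$. For restricted $\lambda$ these are the simple quotients of the Weyl modules. The basic problem is to find their characters.

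### Previous results

In finite type the answer is Lusztig's formula. It was proved at roots of unity by Kazhdan–Lusztig and Kashiwara–Tanisaki, and for large $p$ by Andersen–Jantzen–Soergel [AJS]. Williamson [Wi] showed that $p$ must be large. In affine type and characteristic zero, the noncritical characters were determined in [KT].

In affine type and characteristic $p$, only special characters were known.

- Mathieu [Ma] computed $\operatorname{ch}L_p(-\rho)$, and [AW] realized this module as a baby Wakimoto module.
- Level one was treated by De Concini–Kac–Kazhdan, Chari–Jing and Brundan–Kleshchev; see [La].
- Lai [La] constructed homomorphisms between Weyl modules and stated a linkage conjecture.

The center at the critical level was determined by Arakawa–Topley–Villarreal [ATV], and the Harish-Chandra center at noncritical levels by Dhillon–Losev [DL]. The latter authors expect category $\mathcal O$ to be governed by a double affine Hecke category. Double affine $R$-polynomials were studied in [Mu, HP]. Wang [Wa] wrote that a Lusztig-type conjecture "seems to be out of reach in the infinite-dimensional setting for now". I know of no earlier general character formula for $L_p(\lambda)$ or $L_\zeta(\lambda)$.

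### Notation

We write $\alpha_i$ $(i\in I)$ for the simple roots, with affine node $0$. The symbols $P$, $Q\supset Q_+$, $W$, $\rho$, $\delta$, $c$ have their usual meanings. Short roots have square length $2$, and $h,h^\vee$ are the Coxeter and dual Coxeter numbers. The *degree* $\deg\gamma$ of $\gamma\in Q$ is its $\alpha_0$-coefficient. The *shifted level* of $\lambda$ is $\kappa(\lambda)=\langle\lambda+\rho,c\rangle$.

Throughout, $\zeta$ has order $\ell>1$ prime to $6h^\vee$. We fix a shifted level $\kappa$ prime to $\ell$ and consider highest weights of that shifted level.

### The polynomials

For a positive real root $\beta$, let $r_\beta(\lambda)\in\{0,\dots,\ell-1\}$ be the residue of $\langle\lambda+\rho,\beta^\vee\rangle$. Choose two infinite reduced words whose inversion sequences $\beta_1^+,\beta_2^+,\dots$ and $\beta_1^-,\beta_2^-,\dots$ together list each positive real root once [BK, §1.4]. Put
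$$n_k^\pm(\lambda)=\#\{j<k: r_{\beta_j^\pm}(\lambda)\ne0\}.$$

We use triangular operators $Xe^\lambda=\sum_{\mu\le\lambda}X_{\mu\lambda}e^\mu$ with entries in $\mathbb Z[v^{\pm1}]$. A bar denotes $v\mapsto v^{-1}$. For $\beta=\beta_k^\pm$ and $\lambda'=\lambda-r_\beta(\lambda)\beta$, define
$$D_k^\pm e^\lambda=\begin{cases}v^{\,n_k^\pm(\lambda')-n_k^\pm(\lambda)}\,e^{\lambda'}&\text{if }r_\beta(\lambda)\ne0,\\0&\text{otherwise.}\end{cases}$$
Set
$$B_k^\pm=\frac{1+vD_k^\pm}{1+v^{-1}D_k^\pm},\qquad B^\pm=\cdots B_3^\pm B_2^\pm B_1^\pm,\qquad R=(\overline{B^-})^{-1}B^+ .$$
Each entry of $R$ involves only finitely many factors.

### Results

**Theorem A.** *There is a unique unitriangular operator $d$ with $d=\bar dR$ and $d_{\mu\lambda}\in v\mathbb Z[v]$ for $\mu<\lambda$. The polynomials $d_{\mu\lambda}$ have nonnegative coefficients, and*
$$\operatorname{ch}L_\zeta(\lambda)=\sum_{\mu\le\lambda}(d^{-1})_{\mu\lambda}(1)\;e^\mu\prod_{\beta>0}\Big(\frac{1-e^{-\ell\beta}}{1-e^{-\beta}}\Big)^{\operatorname{mult}\beta}.\tag{1}$$

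The product in (1) is over all positive roots, real and imaginary. The polynomials are computed by the Kazhdan–Lusztig recursion
$$d_{\mu\lambda}-\bar d_{\mu\lambda}=\sum_{\mu\le\nu<\lambda}\bar d_{\mu\nu}R_{\nu\lambda}.\tag{2}$$

**Theorem B.** *Let $\ell=p>\max(h,3)$ be prime and $p\nmid\kappa(\lambda)$. Then $\dim L_p(\lambda)_\mu$ is at most the coefficient of $e^\mu$ in (1). Moreover:*

1. *For each $N$ there is $p_0(\mathfrak g,N)$ such that, for $p>p_0$, equality holds for all such $\lambda$ whenever $\deg(\lambda-\mu)\le N$.*
2. *For each dominant $\lambda$ there is $p_0(\lambda)$ such that, for $p>p_0$, equality holds whenever $\deg(\lambda-\mu)<p$.*

The case $N=0$ is the finite type comparison of [AJS]. Proposition 5.2 also gives an exact, less explicit formula for every $p>\max(h,3)$ when $\lambda-\mu\not\ge p\delta$.

**Corollary C.** *Let $\mathfrak g=\widehat{\mathfrak{sl}}_2$ and $\lambda=\Lambda_0+2\Lambda_1$, and let $\chi$ denote the Weyl–Kac character. For all large $p\equiv2\pmod 5$,*
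$$\operatorname{ch}L_p(\lambda)=\chi(\lambda)-\chi\big(\lambda-\alpha_1-\tfrac{p-2}{5}\delta\big)\quad\text{in degrees}<p.$$
*So this level $3$ Weyl module is reducible for infinitely many $p$, contrary to [Wa, Conjecture 2].*

We do not treat shifted levels sharing a factor with $\ell$, which include the critical level. In characteristic $p$, Theorem B gives only an upper bound in degrees $\ge p$, and the constants $p_0$ are not explicit.

### Method and credit

We join the deformed baby Verma module to its dual by a chain of lattices, with one step for each real root. The two halves of the chain meet in a quantum analogue of the baby Wakimoto module. Frobenius weights give two opposite inequalities at each step, and these determine its graded class.

Twisted baby Verma modules come from [AJS], and the use of weights in a deformation from [BB]. The sheaves are those of Bezrukavnikov–Finkelberg–Schechtman [BFS]; we prove the deformed affine version that we need. Sawin–Whitehead [SW] used Frobenius on such sheaves to relate cohomology groups of Nichols algebras. The definition of $R$ is modelled on Dyer's reflection-order formula [Dy]. Section 5 combines Fiebig's moment graph method [Fi], Gaitsgory's mixed quantum group, Feigin's homomorphism to a quantum torus, and the complex powers of [MFF].

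## 2. Twisted baby Verma modules

### 2.1. Facts about the quantum group

Let $O$ be the completed local ring of $\mathbb C[q]$ at $q=\zeta$. Let $\mathbf f_O$ be the $O$-form of $U_q^-$ generated by the $F_i$, with Lusztig's bilinear form [Lu]. We use the following facts, referred to as (PBW).

- Ordered monomials in the root vectors $F_\beta$ ($\beta>0$ real) and $F_{n\delta,i}$ ($n>0$, $i\ne0$) form a basis of $\mathbf f_O$. In the associated graded algebra of the lexicographic filtration, root vectors of degrees $\beta,\beta'$ commute up to $q^{\pm(\beta,\beta')}$. See [Be] and [BK, §§1.7–1.9].
- In this basis the form is a tensor product [Da]. On $O[F_\beta]$, the value $(F_\beta^k,F_\beta^k)$ is a unit times $[k]_{q_\beta}!$. On $O[F_{n\delta,i}:i\ne0]$, it is the symmetric algebra form attached to the matrix $([na_{ij}]_{q_i})$, up to rescaling rows and columns by units.
- At $q=\zeta$ this matrix is zero if $\ell\mid n$, and invertible otherwise [BK, Corollary 2.1].

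Let $\mathfrak u^-$ be the quotient of $\mathbf f_O/(q-\zeta)$ by the radical of the form. By (PBW), its character is the product in (1).

Let $\mathfrak u=\mathfrak u^-\otimes\mathbb C[K_i^{\pm1}]\otimes\mathfrak u^+$ be the corresponding quantum group. It has Lusztig automorphisms $T_i$, acting on degrees by $s_i$ [He]. The automorphism $T_i$ exchanges $E_i$ and $F_i$ up to a sign and $K_i^{\pm1}$. It preserves the subalgebra $\mathfrak p_i=\langle\mathfrak u^{\ge0},F_i\rangle$, over which $\mathfrak u$ is free.

Put $S=\mathbb C[[x_i:i\in I]]$, and $x_\gamma=\sum\gamma_ix_i$ for $\gamma=\sum\gamma_i\alpha_i$. We consider $P$-graded $\mathfrak u\otimes S$-modules on which $K_i$ acts in weight $\nu$ by $\zeta^{(\nu,\alpha_i)}e^{x_i}$. Let $\Delta(\lambda)$ be the baby Verma module, free over $\mathfrak u^-\otimes S$, and let $\nabla(\lambda)$ be its contravariant dual.

The quantum Casimir operator [Lu, §6.1], formed from dual bases of $\mathfrak u^\pm$, gives the following.

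**(Cas)** If a quotient of $\Delta(\lambda)\otimes k(\mathfrak p)$ has a nonzero singular vector of weight $\lambda-\gamma$, then $x_\gamma\in\mathfrak p$.

Here $k(\mathfrak p)$ is the residue field of a prime $\mathfrak p$ of $S$. In particular $\Delta(\lambda)$ is generically simple, and the Shapovalov form embeds it in $\nabla(\lambda)$. The module $\nabla(\lambda)$ is the largest submodule of $\Delta(\lambda)\otimes\operatorname{Frac}S$ with the same $\lambda$-weight space as $\Delta(\lambda)$.

### 2.2. The chain of lattices

Fix one of the two reduced words, $s_{i_1}s_{i_2}\cdots$, and omit the sign.

**Lemma 2.1.** *There are $S$-free submodules $\Delta(\lambda)=\Delta^0(\lambda)\subset\Delta^1(\lambda)\subset\cdots\subset\nabla(\lambda)$, each generated by a weight space of rank one, with the following property. Let $\beta=\beta_k$. If $r_\beta(\lambda)=0$, then $\Delta^k(\lambda)=\Delta^{k-1}(\lambda)$. Otherwise $x_\beta\Delta^k(\lambda)\subset\Delta^{k-1}(\lambda)$, the module*
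$$N^k(\lambda)=\Delta^{k-1}(\lambda)/x_\beta\Delta^k(\lambda)$$
*is nonzero and free over $S/x_\beta$, and $\Delta^k(\lambda)/\Delta^{k-1}(\lambda)\cong N^k(\lambda')$.*

*Proof.* We construct $\Delta^k(\lambda)$ as the baby Verma module for $T_{i_1}\cdots T_{i_k}(\mathfrak u^{\ge0})$ whose generator has weight
$$\lambda_k=\lambda-(\ell-1)(\beta_1+\dots+\beta_k).$$
Put $T=T_{i_1}\cdots T_{i_{k-1}}$, $E=TE_{i_k}$, $F=TF_{i_k}$ and $r=r_\beta(\lambda)$. Then $\Delta^{k-1}(\lambda)$ is induced from the $T\mathfrak p_{i_k}$-module $Y$ with basis $F^jm$, $0\le j<\ell$, where $m$ is the generator.

Since $\beta_1+\dots+\beta_{k-1}=\rho-s_{i_1}\cdots s_{i_{k-1}}\rho$, we have $\langle\lambda_{k-1},\beta^\vee\rangle+1\equiv r\pmod\ell$. So for $0<j<\ell$ the vector $EF^jm$ is a unit times $F^{j-1}m$, except that for $j=r$ there is an extra factor $x_\beta$.

Let $Y'=Y$ if $r=0$. Otherwise obtain $Y'$ by dividing the vectors $F^jm$ with $j\ge r$ by $x_\beta$. Then $Y'$ is generated by its lowest vector, so inducing it gives the required $\Delta^k(\lambda)$. The quotient $Y'/Y$ is the module $Y/x_\beta Y'$ belonging to $\lambda'$. Exactness of induction gives the assertions about $N^k$.

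The weights of $\Delta^k/\Delta^{k-1}$ are at most $\lambda-\beta_k$. So the top weight space is unchanged, and $\Delta^k\subset\nabla$. ∎

Let $\nabla^k(\lambda)$ be the dual lattice of $\Delta^k(\lambda)$ for the Shapovalov form. Both chains stabilize in each weight. We now restore the signs.

**Lemma 2.2.** $\ \bigcup_k\Delta_+^k(\lambda)=\bigcap_k\nabla_-^k(\lambda)$, *and likewise with the signs exchanged.*

This common module plays the role of the baby Wakimoto module.

*Proof.* Both sides have free weight spaces. It suffices to compare them after localizing at a prime $\mathfrak p$ of height one.

Suppose first that $\mathfrak p=(x_\beta)$ with $\beta=\beta_k^\pm$. Then the $k$-th step of the chain with that sign is the only step that can be nontrivial at $\mathfrak p$. We claim that $\Delta^k_{\mathfrak p}=\nabla_{\mathfrak p}$ for that chain.

Apply (Cas) to the twisted triangular decomposition. Over $k(\mathfrak p)$, every singular vector of a quotient of $\Delta^{k-1}$ lies in the image of $Y$. If $r=0$, it follows that $\Delta^k\otimes k(\mathfrak p)$ is simple. If $r\ne0$, it follows that $N^k(\lambda)$ and $N^k(\lambda')$ are simple over $k(\mathfrak p)$. Since $\Delta^k\otimes k(\mathfrak p)$ has simple head, its socle is then $N^k(\lambda)$.

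In both cases every nonzero submodule contains the weight $\lambda$. So $\Delta^k\to\nabla$ is injective, hence bijective, over $k(\mathfrak p)$. This proves the claim. Thus both sides of the lemma localize to $\nabla_{\mathfrak p}$ if $\beta$ is in the $+$ list, and to $\Delta_{\mathfrak p}$ if it is in the $-$ list.

Suppose now that $\mathfrak p$ contains no $x_\beta$ with $\beta$ real. We show that $\Delta(\lambda)\otimes k(\mathfrak p)$ is simple. Let $\theta\in\mathfrak u^-\otimes k(\mathfrak p)$ give a singular vector of weight $\lambda-\gamma\ne\lambda$, and put $\operatorname{tr}=(\theta,\cdot)$.

The commutator with $E_i$ is expressed through the adjoints of left and right multiplication by $F_i$ [Lu, 1.2.13, 3.1.6]. So singularity says that
$$\operatorname{tr}(yz)=\sigma(\eta)\operatorname{tr}(zy),\qquad \sigma(\eta)=\zeta^{(2\lambda+2\rho-\gamma,\eta)}e^{2x_\eta},$$
for $z=F_i$ and $\eta=\alpha_i$. The same identity follows for every $z$ of weight $-\eta$.

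We show by lexicographic induction that $\operatorname{tr}$ kills each PBW monomial $m$.

- If $m$ has a factor $F_\beta$, move it to each end. This gives $(1-\zeta^a\sigma(\beta))\operatorname{tr}(m)=0$ for some $a$. The first factor is nonzero because $x_\beta\notin\mathfrak p$.
- If $m$ has a factor $F_{n\delta,i}$ with $\ell\nmid n$, the same argument gives $(1-\sigma(n\delta))\operatorname{tr}(m)=0$. The first factor is a unit, because $\gcd(\kappa,\ell)=1$ implies $\zeta^{2n(\lambda+\rho,\delta)}\ne1$.
- Every remaining monomial lies in the radical.

Hence $\theta=0$. ∎

## 3. Frobenius weights

Specialize all $x_i$ to $t$, and put $A=\mathbb C[[t]]$. Then $x_\beta$ becomes $\operatorname{ht}(\beta)t$. By (Cas), the inclusions of Section 2 remain inclusions.

Fix a weight $\lambda_0$ and an integer $n$. A *truncated module* is an $A$-module graded by the weights $\lambda_0-\gamma$ with $\gamma\in Q_+$ and $\operatorname{ht}\gamma\le n$, together with $A$-linear operators $E_i,F_i$ of degrees $\pm\alpha_i$. No relations are imposed. In Sections 3 and 4 we truncate all modules by discarding the lower weights.

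Truncation is exact, and the nonzero truncations of the $L_\zeta(\mu)$ are simple. If a module is generated by a weight space that survives, so is its truncation, because $\mathfrak u=\mathfrak u^-\mathfrak u^{\ge0}$.

A *lattice* is a submodule of finite colength in some $\nabla_A(\mu)$.

**Proposition 3.1.** *There is a class of lattices, called stable, and for stable $M'\subset M$ there is a class*
$$[M/M']=\sum_\nu a_\nu(v)e^\nu,\qquad a_\nu\in\mathbb N[v^{\mathbb R}],\quad a_\nu(1)=[M/M':L_\zeta(\nu)].$$
*Call the exponents of $v$ the $v$-degrees of the composition factors. The following hold.*

*(a) Classes are additive. If $M,M'$ are stable, so are $tM,tM'$, and $[tM/tM']=v^2[M/M']$. The factor $L_\zeta(\mu)$ of $\nabla_A(\mu)/t\nabla_A(\mu)$ has $v$-degree $0$.*

*(b) A lattice $M$ is stable if $M/tM$ has a simple head, or a simple socle, containing a weight of multiplicity one in $M/tM$.*

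*(c) Suppose $t$ kills $M/M'$. If $M/M'$ has simple head of $v$-degree $a$, its other factors have $v$-degree at least $a+1$. If it has simple socle of $v$-degree $a$, its other factors have $v$-degree at most $a-1$.*

*(d) If two such subquotients, possibly of different $\nabla_A(\mu)$, are isomorphic and have only scalar endomorphisms, their classes differ by a power of $v$.*

The proof occupies the rest of this section.

### Step 1. Factorizable sheaves

Let $X^\gamma$ be the space of tuples $f=(f_i)$ of monic polynomials of degrees $\gamma_i$. We view $f$ as a configuration of $I$-coloured points in $\mathbb C$. Let $Y^\gamma$ be the open subset with no point at $0$.

For $u=\zeta^ae^{bt}$ with $a\in\mathbb Z$ and $b\in\mathbb Q$, let $\mathcal L_u$ be the rank one local system on $\mathbb G_m$ with monodromy $u$, rigidified at $1$. Its coefficients are in $A$, or in $\mathbb C$ if $b=0$. Write $\mathcal L_u(g)$ for its pullback by a function $g$. Trivialize $\mathcal L_u$ over $\mathbb R^\times$ so that a counterclockwise half-turn acts by the square root of $u$ of the same form. These data are multiplicative in $u$ and $g$.

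Let $\Omega^\gamma$ be the intermediate extension to $Y^\gamma$, from the locus of distinct points, of
$$\operatorname{sgn}\otimes\bigotimes_i\mathcal L_{\zeta^{-(\alpha_i,\alpha_i)}}(\operatorname{disc}f_i)\otimes\bigotimes_{i<j}\mathcal L_{\zeta^{-2(\alpha_i,\alpha_j)}}(\operatorname{Res}(f_i,f_j))\,[\operatorname{ht}\gamma].$$
Here $\operatorname{sgn}$ is the sign local system of the set of all the points. It cancels the orientation signs caused by reordering them. Put
$$\mathcal K_\mu(f)=\bigotimes_i\mathcal L_{\zeta^{2(\mu,\alpha_i)}e^{2t}}(f_i(0)).$$

On the locus of disjoint pairs $(f,f')\in X^\gamma\times Y^{\gamma'}$, the multiplication map $m$ to $X^{\gamma+\gamma'}$ is étale. On this locus put
$$\mathcal C=\mathcal K_{\lambda_0}(f')\otimes\bigotimes_{i,j}\mathcal L_{\zeta^{-2(\alpha_i,\alpha_j)}}(\operatorname{Res}(f_i,f_j')).$$
Multiplicativity of resultants and discriminants gives associative factorization isomorphisms for the $\Omega^\gamma$.

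An object of the category $\mathcal P$ is a family of perverse sheaves $\mathcal F^\gamma$ on $X^\gamma$, $\operatorname{ht}\gamma\le n$, with a nilpotent action of $t$ and $A$-linear isomorphisms
$$m^*\mathcal F^{\gamma+\gamma'}\cong(\mathcal F^\gamma\boxtimes\Omega^{\gamma'})\otimes_A\mathcal C .\tag{3}$$
These are required to be unital, and associative with respect to the factorization of $\Omega$. Morphisms are the $A$-linear maps respecting (3). The category $\mathcal P$ is abelian of finite length.

Let $\mu=\lambda_0-\eta$. Adding the divisor $\eta\cdot0$ gives an affine embedding $j:Y^{\gamma-\eta}\to X^\gamma$. For an $A$-module $V$ of finite length put
$$\mathcal D(\mu,V)^\gamma=j_!(\Omega\otimes\mathcal K_\mu\otimes_AV),\qquad\mathcal N(\mu,V)^\gamma=j_*(\Omega\otimes\mathcal K_\mu\otimes_AV),$$
taking both to be zero if $\gamma\not\ge\eta$. By étale base change and the Künneth formula these are objects of $\mathcal P$. Both are exact in $V$.

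Let $\mathcal F\in\mathcal P$, and let $\eta$ be minimal with $\mathcal F^\eta\ne0$. By (3), $\mathcal F^\eta$ is a module $V$ placed at the origin. Consider the open subset of $X^\gamma$ where the multiplicity of $0$ is at most $\eta$. There (3) identifies $\mathcal F^\gamma$ with $\Omega\otimes\mathcal K_\mu\otimes V$, supported on the closed subset $Y^{\gamma-\eta}$. Adjunction gives maps
$$\mathcal D(\mu,V)\to\mathcal F\to\mathcal N(\mu,V)\tag{4}$$
that are the identity on the $\eta$-component. They respect (3) by associativity.

It follows that the simple objects are the images $\mathcal I(\mu)$ of $\mathcal D(\mu,\mathbb C)\to\mathcal N(\mu,\mathbb C)$. Their components are intersection complexes of local systems of finite order. We also obtain the following.

**(∗)** A nonsplit extension $0\to\mathcal I(\nu)\to\mathcal F\to\mathcal I(\mu)\to0$ is a quotient of $\mathcal D(\mu,\mathbb C)$, or a subobject of $\mathcal N(\nu,\mathbb C)$, or has $t\ne0$.

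Indeed, if $\nu\not\ge\mu$, the image of the first map in (4) is either $\mathcal F$ or a complement to $\mathcal I(\nu)$. If $\nu>\mu$, argue dually with the second map. If $\nu=\mu$ and $t=0$, then $\mathcal F$ is the image of $\mathcal D(\mu,\mathbb C^2)\to\mathcal N(\mu,\mathbb C^2)$, which splits.

### Step 2. An exact functor to truncated modules

Let $Z^\pm\subset X^\gamma$ be the set of configurations contained in $\pm\mathbb R_{\ge0}$. Let $\xi$ be the sum of the real parts of the points. Let $\mathcal F$ be constructible for the stratification by coincidences among the points and with $0$. We claim that for $C\ge0$ the natural maps
$$R\Gamma_{Z^-}(X^\gamma,\mathcal F)\to R\Gamma_{\{\xi\le C\}}(X^\gamma,\mathcal F)\to R\Gamma_c(Z^+,\mathcal F)\tag{5}$$
are isomorphisms.

We may order the points and take invariants afterwards. By dilation invariance we may assume $C=0$, and we may identify the last term with sections on $Z^+$ supported at the origin.

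For the second map, multiply all imaginary parts and all negative real parts by $s\in[0,1]$. This preserves the strata for $s>0$. It retracts $X^\gamma$ onto $Z^+$, and $\{\xi>0\}$ onto $Z^+\setminus\{0\}$. So restriction is an isomorphism on cohomology in both cases, as required.

For the first map, Verdier duality reduces us to showing that $R\Gamma_c(\{\xi\le0\}\setminus Z^-,\mathcal F)=0$. Project to the vector of imaginary parts. Over a nonzero vector, translate all the nonreal points by a common real number. Over the zero vector, dilate the negative points. In each case the fibre is fibred by closed half-lines along which $\mathcal F$ is constant, so its compactly supported cohomology vanishes. This proves the claim.

For perverse $\mathcal F$, the support condition puts the last term of (5) in degrees $\le0$, and the cosupport condition puts the first in degrees $\ge0$. So (5) defines an exact functor $\Phi$ to vector spaces.

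For $\mathcal F\in\mathcal P$, place $\Phi(\mathcal F^\gamma)$ in weight $\lambda_0-\gamma$. Define operators as follows, using (3) and the real trivializations.

- In the $Z^+$ description, $F_i$ is extension by zero from the open set with one point of colour $i$ in $(1,\infty)$ and all others in $[0,1)$.
- In the $Z^-$ description, $E_i$ is restriction to the open set with one point of colour $i$ in $\operatorname{Re}z<-1$ and all others in $\operatorname{Re}z>-1$.

In each case the extra point contributes a one-dimensional Künneth factor, which we trivialize once and for all. Thus $\Phi$ is an exact functor from $\mathcal P$ to truncated modules.

### Step 3. The standard objects

We show that, for a suitable normalization of the $E_i$,
$$\Phi\mathcal D(\mu,A/t^N)=\Delta_A(\mu)/t^N,\qquad\Phi\mathcal N(\mu,A/t^N)=\nabla_A(\mu)/t^N.\tag{6}$$
Adding points at $0$ does not affect the definitions, so we may take $\lambda_0=\mu$.

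Let $\iota$ be the inclusion of the locus of distinct nonzero points. Let $\mathcal L$ be the restriction of $\Omega\otimes\mathcal K_\mu\otimes A/t^N$ to this locus. The operators $E_i,F_i$ are defined in the same way on $\Phi(\iota_!\mathcal L)$ and $\Phi(\iota_*\mathcal L)$.

The open chambers of $Z^\pm$ are indexed by words in $I$. So $\Phi(\iota_!\mathcal L)$ is free on the words $F_{i_m}\cdots F_{i_1}$, and $\Phi(\iota_*\mathcal L)$ is dual to the free module on the words $E_{j_1}\cdots E_{j_m}$. We compute the matrix of the canonical map between them.

Choose $0<a_1<\dots<a_m$ and $0<b_1<\dots<b_m$. Define two cycles:

- $\Gamma$ has one point of colour $i_k$ on each parabola $(a_k+\sqrt{-1}\,\mathbb R)^2$;
- $\Gamma'$ has one point of colour $j_k$ on each parabola $(\mathbb R+\sqrt{-1}\,b_k)^2$.

Both are closed in $X^\gamma$ and consist of configurations of distinct nonzero points. The function $\xi$ is bounded above on $\Gamma$, and $\Gamma$ meets $Z^+$ transversally in one point. So $\Gamma$ represents the word $F_{i_m}\cdots F_{i_1}$ in the middle term of (5). Similarly, $\Gamma'\cap\{\xi\le C\}$ is compact, and $\Gamma'$ meets $Z^-$ transversally in one point. So integration over $\Gamma'$ is the coordinate $E_{j_1}\cdots E_{j_m}$.

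The matrix entry is therefore the twisted intersection number of $\Gamma$ and $\Gamma'$. Their intersection points are
$$z_k=w_k^2,\qquad w_k=a_k+\sqrt{-1}\,\epsilon_kb_{\sigma(k)},$$
where $\epsilon_k=\pm1$ and $\sigma$ is a permutation with $j_{\sigma(k)}=i_k$. The local intersection sign is $\prod\epsilon_k$.

Follow a path in $\Gamma$ from its real point to this intersection point, and then in $\Gamma'$ to its real point. The argument of $z_k$ changes by $\pi\epsilon_k$. For $k'<k$, each of $w_k\pm w_{k'}$ makes a quarter-turn from the positive real axis to the imaginary axis. So the argument of $z_k-z_{k'}$ changes by $\pi\epsilon_k$ if $\sigma(k')<\sigma(k)$, and by $0$ otherwise. Summing over $\epsilon$ and $\sigma$ gives
$$\sum_\sigma\prod_k(u_k-u_k^{-1}),\qquad u_k=\zeta^{(\mu,\alpha_{i_k})}e^t\prod_{k'<k,\ \sigma(k')<\sigma(k)}\zeta^{-(\alpha_{i_k},\alpha_{i_{k'}})}.$$
This is the Shapovalov pairing for the relations $[E_i,F_j]=\delta_{ij}(K_i-K_i^{-1})$. Rescaling each $E_i$ by a constant gives the usual relations.

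Exactness of $j_!$ and $j_*$ factors the canonical map as
$$\iota_!\mathcal L\twoheadrightarrow\mathcal D\to\mathcal N\hookrightarrow\iota_*\mathcal L.$$
Apply $\Phi$ and pass to the limit over $N$. All four terms become free $A$-modules. The first map is surjective, and the last is injective modulo $t$. The middle map is invertible after inverting $t$: by the key lemma of [Bei], its kernel and cokernel are killed by a power of $t$ independent of $N$.

So the second term is the image of the Shapovalov map, which is $\Delta_A(\mu)$. The third is the saturation of that image, which is $\nabla_A(\mu)$. On the image, the $F_i$ are the standard operators because they are so on the first term. The $E_i$ are standard because they are so on the last term. Both are then standard on the saturation. This proves (6).

### Step 4. Full faithfulness

By (6), $\Phi\mathcal I(\mu)=L_\zeta(\mu)$. Nonzero quotients of baby Verma modules are indecomposable, as are nonzero submodules of their duals. So by (∗), $\Phi$ is injective on $\operatorname{Ext}^1$ between simple objects.

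Induction on length and the five lemma show that $\Phi$ is bijective on all Hom groups and injective on all $\operatorname{Ext}^1$ groups. In particular every simple submodule of $\Phi\mathcal F$ comes from a subobject. By induction, $\Phi$ identifies the subobjects of $\mathcal F$ with the submodules of $\Phi\mathcal F$.

### Step 5. Frobenius

Identify $\mathbb C$ with $\overline{\mathbb Q}_l$. We are using finitely many varieties. On each, our sheaves are successive extensions of finitely many intersection complexes of local systems of finite order. By [BBD, §6.1] we may transport these sheaves, their morphisms and the operations of Step 1 to $\overline{\mathbb F}_{\mathsf q}$, for a suitable finite field with $\mathsf q\equiv1\pmod\ell$.

Give $\Omega$ its natural Frobenius structure, with half Tate twists making each $\Omega^\gamma$ pure of weight $0$. Frobenius pullback takes $\mathcal L_u$ to $\mathcal L_{u^{\mathsf q}}$. So Frobenius pullback, followed by rescaling the action of $t$ by $\mathsf q$, is an autoequivalence $\operatorname{Fr}$ of $\mathcal P$.

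There are isomorphisms $\operatorname{Fr}\mathcal N(\mu,A/t^N)\cong\mathcal N(\mu,A/t^N)$, compatible as $N$ varies. They make every $\mathcal I(\mu)^\gamma$ pure of weight $0$ [BBD, 5.3.2]. The operator $t$ is a multiple of the logarithm of tame monodromy, so it lowers weights by $2$.

By Step 4, $\operatorname{Fr}$ permutes the lattices in $\nabla_A(\mu)$. It preserves inclusions, multiplication by $t$, and the isomorphism types of simple subquotients. Call a lattice *stable* if it is fixed.

A quotient of stable lattices inherits a Frobenius structure, and it has a composition series preserved by that structure. On each factor the structure is a scalar multiple of the one on $\mathcal I(\nu)$, so it has a real weight $w$. Let this factor contribute $v^{-w}e^\nu$ to the class.

Property (a) is now immediate. Property (d) holds because two Frobenius structures on an object with scalar endomorphisms are proportional.

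For (b), let $\nu$ be the weight in question. In the head case, $M$ is generated by $M_\nu$. In the socle case, $M$ is the largest submodule of $M[t^{-1}]$ with $\nu$-weight space $M_\nu$. The lattice $\operatorname{Fr}M$ has the same property, so $\operatorname{Fr}M=t^kM$ for some $k$. Comparing colengths gives $k=0$.

For (c), work in the subcategory where $t=0$. A sheaf $j_!(\cdot)$ has no nonzero quotient supported on the boundary, and dually for $j_*$. So by (∗), $\operatorname{Ext}^1(\mathcal I(\mu),\mathcal I(\nu))$ embeds in
$$\bigoplus_\gamma\operatorname{Ext}^1_{X^\gamma}(\mathcal I(\mu)^\gamma,\mathcal I(\nu)^\gamma).$$
The latter has weights $\ge1$ [BBD, 5.1.15].

The radical filtration is preserved by Frobenius. Suppose the weight $w$ occurs in its $k$-th layer, $k>0$. Choose a Frobenius-equivariant simple quotient of that layer with weight $w$. The resulting extension of the previous layer is nonsplit and Frobenius invariant. So the previous layer contains a weight $\ge w+1$. Induction on $k$ proves the head case of (c), and the socle case is dual. ∎

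## 4. Proof of Theorem A

Fix $\lambda_0$ and $n_0$. We prove the matrix identities for weights $\lambda_0-\gamma$ with $\operatorname{ht}\gamma\le n_0$, ignoring $e^\nu$ for all lower $\nu$. Only finitely many modules $\Delta_\pm^k(\lambda)$ are involved. Choose $n$ so large that their generating weight spaces survive truncation.

Each $\Delta^k/t\Delta^k$ then has simple head, and each $\nabla^k/t\nabla^k$ has simple socle. By Proposition 3.1(b), these lattices are stable. Define operators
$$\mathsf\Delta^ke^\lambda=[\Delta^k(\lambda)/t\Delta^k(\lambda)],\qquad \mathsf V^ke^\lambda=[\nabla^k(\lambda)/t\nabla^k(\lambda)].$$
They are unitriangular by (a).

Suppose $r_{\beta_k}(\lambda)\ne0$. Put $N=\Delta^{k-1}/t\Delta^k$ and $N'=\Delta^k/\Delta^{k-1}$. By (a),
$$\mathsf\Delta^{k-1}e^\lambda=[N]+v^2[N'],\qquad\mathsf\Delta^ke^\lambda=[N]+[N'].$$
Let $a$ and $a'$ be the $v$-degrees of the heads of $N$ and $N'$. These are also the heads of $\Delta^{k-1}/t\Delta^{k-1}$ and $\Delta^k/t\Delta^k$. Applying (c) to these two modules gives
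$$a'+2\ge a+1,\qquad a\ge a'+1 .$$
Hence $a'=a-1$. By induction on $k$ we get $a=-n_k(\lambda)$.

Lemma 2.1 and property (d) now give
$$[N']=v^{\,n_k(\lambda')-n_k(\lambda)-1}[N^k(\lambda')].$$
Put $\mathsf Ne^\lambda=[N^k(\lambda)]$, or $\mathsf Ne^\lambda=\mathsf\Delta^ke^\lambda$ when $r_{\beta_k}(\lambda)=0$. We have shown that
$$\mathsf\Delta^{k-1}=\mathsf N(1+vD_k),\qquad\mathsf\Delta^k=\mathsf N(1+v^{-1}D_k).$$
Therefore $\mathsf\Delta^{k-1}=\mathsf\Delta^kB_k$.

For the dual chain, put $N^\vee=\nabla^k/t\nabla^{k-1}$ and $N'^\vee=\nabla^{k-1}/\nabla^k$. Then
$$\mathsf V^{k-1}e^\lambda=[N^\vee]+[N'^\vee],\qquad\mathsf V^ke^\lambda=[N^\vee]+v^2[N'^\vee].$$
The socle case of (c) shows that the socles of $N^\vee$ and $N'^\vee$ have $v$-degrees $n_k(\lambda)$ and $n_k(\lambda)-1$. As before, we obtain $\mathsf V^{k-1}=\mathsf V^k\overline{B_k}$.

Put $d=\mathsf\Delta^0$ and $d'=\mathsf V^0$. By Lemma 2.2, $\mathsf\Delta_+^k=\mathsf V_-^k$ in our range for large $k$. So $d(B^+)^{-1}=d'(\overline{B^-})^{-1}$, that is,
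$$d=d'R .$$

By (c), the off-diagonal entries of $d$ involve only positive powers of $v$, and those of $d'$ only negative powers. There is only one such factorization of $R$. Indeed, if $f=f'R$ is another, then $df^{-1}=d'f'^{-1}$ is of both kinds and so equals $1$.

Exchanging the two words and applying the bar gives $\bar d'=\bar dR$. By uniqueness $d'=\bar d$, so $d=\bar dR$. The recursion (2) shows that all exponents are integers. Thus $d_{\mu\lambda}\in v\mathbb N[v]$ for $\mu<\lambda$.

Finally, $d_{\mu\lambda}(1)$ is the multiplicity of $L_\zeta(\mu)$ in the baby Verma module of highest weight $\lambda$. Inverting this matrix gives (1). ∎

## 5. Characteristic $p$

Now $\ell=p>\max(h,3)$ is prime and $p\nmid\kappa$.

### 5.1. Two deformed categories

We treat two cases together:

- **(cl)** $O=\mathbb Z_p$, $\pi=p$, $q=1$;
- **(qu)** $O=\mathbb C[[\pi]]$, $q=\zeta e^{\pi/p}$.

From now on $S=O[[y_i:i\in I]]$ and $\mathbb K=\operatorname{Frac}S$. Let $y$ be the formal weight with $\langle y,\alpha_i^\vee\rangle=y_i$, and put $y_\beta=\langle y,\beta^\vee\rangle$. In case (qu), $q^{y_i}$ means $e^{y_i}$. Brackets denote quantum numbers for the relevant root, so $[a]=a$ in case (cl).

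The element $[\langle\nu+\rho+y,\beta^\vee\rangle-r]$ is a unit unless
$$\langle\nu+\rho,\beta^\vee\rangle=r+mp\quad\text{for some }m\in\mathbb Z.\tag{7}$$
In that case it is a unit times the prime element $y_\beta+m\pi$.

Whenever (7) holds with $r>0$ and $\beta$ a positive real root, draw an edge $\nu-r\beta\to\nu$ with *label* $y_\beta+m\pi$. The labels at any one vertex are pairwise non-associate. Let $\preceq$ be the order generated by the edges.

Consider the algebra generated by the $F_i$, the divided powers $E_i^{(n)}$ and the Cartan part. Its negative part $U^-$ is $U(\mathfrak n^-_{\mathbb Z_p})$ or $\mathbf f_O$. We use $P$-graded modules over $S$ on which the Cartan part acts in weight $\nu$ through $\nu+y$. Let $M(\nu)=U^-\otimes S$ be the Verma module, and $M_0(\nu)$ its reduction modulo the maximal ideal of $S$. Its character is the same in both cases.

The simple quotient $L(\nu)$ of $M_0(\nu)$ is $L_p(\nu)$ or $L_\zeta(\nu)$; compare [Ma, Lemma 1.7]. To see this, translate by $pP$ to make $\nu$ restricted, and take the simple module for the algebra with all divided powers. The subspace generated from its highest vector by the $F_j$ is stable under all $F_i^{(n)}$. This follows from the Serre relations, since $F_i^{(n)}$ kills that vector for $n\ge p$. So the subspace is the whole module. By contravariance, the module is simple under the $E_i,F_i$ alone. In particular $\operatorname{ch}L(\nu)$ is $W$-invariant for restricted $\nu$.

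Let $\mathcal T$ be the algebra over $S$ with invertible generators $z_i$ and relations $z_iz_j=q^{(\alpha_i,\alpha_j)}z_jz_i$ for $i<j$. The $z_i$ satisfy the Serre relations, so $F_i\mapsto z_i$ defines a graded homomorphism $\psi:U^-\to\mathcal T$. Each graded piece of $\mathcal T$ is free of rank one.

### 5.2. Singular vectors

Let $\Lambda$ be a $W$-translate of $\nu+\rho+y$, and let $M_\Lambda$ be the Verma module with generator $m_\Lambda$ of weight $\Lambda-\rho$. For an $S$-module $J$, let $\operatorname{Sing}(\Lambda,\gamma;J)$ be the set of vectors of depth $\gamma$ in $M_\Lambda\otimes J$ killed by all $E_i^{(n)}$, $n>0$.

**Lemma 5.1.** *Let $\gamma\ne0$ and $\gamma\not\ge p\delta$. Let $\mathfrak p\subset S$ be a prime of height one or two, and $J$ a $\mathfrak p$-power torsion $S_{\mathfrak p}$-module. Then*
$$\psi:\operatorname{Sing}(\Lambda,\gamma;J)\to J$$
*is injective. In height one, its image is the $\mathfrak p$-torsion of $J$ if $\gamma=r\beta$ with $r>0$, $\beta$ a positive real root and $[\langle\Lambda,\beta^\vee\rangle-r]\in\mathfrak p$. Otherwise, in height one, its image is zero.*

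*Proof.* We use two tools.

*The Casimir operator.* It is integral at depth $\gamma$. In case (cl) this holds because the invariant form is perfect over $\mathbb Z_p$. In case (qu), (PBW) shows that in degrees $\not\ge p\delta$ the dual lattice of $\mathbf f_O$ lies in the divided power form. Hence
$$[\,2(\Lambda,\gamma)-(\gamma,\gamma)\,]\ \text{ kills }\operatorname{Sing}(\Lambda,\gamma;J).\tag{8}$$

*Reflections.* Here $\gamma$ is arbitrary. Fix $i$ and put
$$F=F_i,\quad E=E_i,\quad a=\langle\Lambda,\alpha_i^\vee\rangle,\quad g=\langle\gamma,\alpha_i^\vee\rangle,\quad b=a-g.$$
The algebra $U^-$ is a skew polynomial ring in $F$ over the subalgebra generated by the $(\operatorname{ad}F)^kF_j$, $j\ne i$; see [Lu, §38.1]. We may localize at $F$.

Conjugation by $F^a$ is defined on $U^-[F^{-1}]\otimes S$ by interpolation from integer $a$. It is integral, because on generators it involves only the binomial coefficients $\binom ak$ with $k\le3$. Define
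$$F^a:M_\Lambda[F^{-1}]\to M_{s_i\Lambda}[F^{-1}],\qquad u\,m_\Lambda\mapsto(F^auF^{-a})\,m_{s_i\Lambda}.$$
This map commutes with $E_j^{(n)}$ for $j\ne i$. For $w$ of depth $\gamma$ and $n>0$,
$$E^{(n)}F^bw=\sum_{s=0}^{n-1}[b][b-1]\cdots[b-s+1]\begin{bmatrix}n-1\\s\end{bmatrix}F^{b-s}E^{(n-s)}w .$$
For large integers $a$ these are the usual commutation formulas, with $m_{s_i\Lambda}=F^am_\Lambda$. They follow in general by Zariski density. So $F^b$ takes singular vectors of depth $\gamma$ to singular vectors of depth $s_i\gamma$ in the localization. It changes $\psi$ by a unit.

Call a real root $\beta$ *integral* if $[\langle\Lambda,\beta^\vee\rangle-k]\in\mathfrak p$ for some integer $k$. For $k>0$ and $u\in U^-$ we have, modulo poles of lower order in $F$,
$$E^{(n)}uF^{-k}m_{s_i\Lambda}\equiv\begin{bmatrix}-k\\n\end{bmatrix}\prod_{j=0}^{n-1}[k+j-a]\;uF^{-k-n}m_{s_i\Lambda}.\tag{9}$$
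The binomial coefficient is a unit for some $n>0$, since its generating series is the inverse of a nonconstant polynomial. So if $\alpha_i$ is not integral, singular vectors have no poles. In that case, by symmetry,
$$\operatorname{Sing}(\Lambda,\gamma;J)\cong\operatorname{Sing}(s_i\Lambda,s_i\gamma;J).\tag{10}$$

We now argue by induction on the height of $\gamma\in Q_+$. If $\gamma=n\delta$, then $0<n<p$ and the element in (8) is a unit. Otherwise $(\gamma,\gamma)>0$, and we can choose $i$ with $g>0$. If $\alpha_i$ is not integral, apply (10). So assume it is integral.

*Height one.* By (8), a nonzero singular vector forces $\gamma=r\alpha_i$. The assertion then follows from
$$E^{(n)}F^rm_\Lambda=\begin{bmatrix}r\\n\end{bmatrix}[a-r]\cdots[a-r+n-1]\,F^{r-n}m_\Lambda,$$
since $[r]\notin\mathfrak p$.

In height two it suffices to treat $J=k(\mathfrak p)$. Let $w\ne0$ be singular.

*Height two, $\pi\notin\mathfrak p$.* Nonzero quantum integers are invertible, and we may regard $a$ as an integer.

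If $a\le0$, then (9) with $n=1$ still excludes poles. So $F^bw$ is a singular vector of $M_{s_i\Lambda}$ of smaller depth.

If $a>0$, then $F^{\max(b,0)}w$ is a nonzero singular vector of negative $\alpha_i$-weight. It must vanish in the quotient by $U^-F^am_\Lambda$, on which $E$ and $F$ are locally nilpotent. So it lies in $U^-F^am_\Lambda\cong M_{s_i\Lambda}$, where its depth is smaller than $\gamma$.

In both cases induction gives $\psi(w)\ne0$, depth zero being trivial.

*Height two, $\pi\in\mathfrak p$.* Every integral root lies in $\pm\alpha_i+p\mathbb Z\delta$. View elements of $Q$ as affine functions, with $\delta=1$. We may apply (10) along any gallery in the strip $0<\alpha_i<p$. All the resulting depths must lie in $Q_+$, so $\gamma\ge0$ on the whole strip.

Hence $\gamma=n\alpha_i+m\delta$ with integers $m\ge0$ and $n=g/2>0$. By (8), $m$ vanishes in $O/\pi$. Since $\gamma\not\ge p\delta$, we get $m=0$. So $w$ is a multiple of $F^nm_\Lambda$, and $\psi(w)\ne0$. ∎

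### 5.3. Multiplicities depend only on the labelled graph

For $\mu\preceq\lambda$, enumerate the interval $[\mu,\lambda]$ as $\mu=\nu_0,\dots,\nu_s=\lambda$, compatibly with $\preceq$. Let $Z$ be the algebra of tuples $(z_\nu)\in S^{[\mu,\lambda]}$ whose entries at the ends of each edge are congruent modulo its label. Let $S_\nu$ be $S$ with $Z$ acting through $z_\nu$.

Put $N_0=S_\mu$ and $m_0=1$. For $j>0$, let $m_j$ be the minimal number of generators of $\operatorname{Ext}^1_Z(N_{j-1},S_{\nu_j})$. Let $N_j$ be the extension of $N_{j-1}$ by $S_{\nu_j}^{m_j}$ defined by a minimal generating set.

**Proposition 5.2.** *Let $\lambda-\mu\not\ge p\delta$. In both cases, $[M_0(\lambda):L(\mu)]$ equals $m_s$ if $\mu\preceq\lambda$, and is zero otherwise.*

*Proof.* Let $\mathbb P$ be the projective cover of $L(\mu)$ among modules with weights $\le\lambda$. As usual it is a summand of an induced module and has a finite Verma flag. Coinduced modules have the same characters as Verma modules, so BGG reciprocity gives
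$$(\mathbb P:M(\nu))=[M_0(\nu):L(\mu)].$$

Over $\mathbb K$, the Casimir operator splits any module $M$ with a Verma flag into simple Verma modules. So if $M(\nu)$ does not occur in the flag,
$$\operatorname{Ext}^1(M,M(\nu))=\operatorname{Hom}(M,M(\nu)\otimes\mathbb K/S).\tag{11}$$
The minimal injective resolution of $S$ gives an exact sequence $0\to\mathbb K/S\to J^1\to J^2$. Here $J^k$ is the sum of the injective hulls of the $S/\mathfrak p$ with $\mathfrak p$ of height $k$.

By Lemma 5.1, Verma modules in our range therefore extend only along edges. We may thus reorder the flag of $\mathbb P$ along any linear extension of $\preceq$. Since $\mathbb P$ has simple head, only weights $\succeq\mu$ occur. We obtain quotients $\mathbb P_j$ containing exactly the factors $M(\nu_0),\dots,M(\nu_j)$, with $\mathbb P_0=M(\mu)$.

Put $m_j'=(\mathbb P:M(\nu_j))$. For $j>0$ there is an exact sequence
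$$\operatorname{Hom}(\mathbb P,M(\nu_j))\to S^{m_j'}\to\operatorname{Ext}^1(\mathbb P_{j-1},M(\nu_j))\to0 .$$
The first map vanishes modulo the maximal ideal, since $\mathbb P$ does not surject onto $M(\nu_j)$. So $\mathbb P_j$ is the extension defined by a minimal generating set of this Ext group.

Let $\mathbb V(M)$ be the $\mu$-weight space of $\mathcal T\otimes_{U^-\otimes S}M$. This functor is exact on modules with Verma flags, and $\mathbb V(M(\nu)\otimes J)=J$. Suppose the flag of $M$ has its weights in $[\mu,\lambda]$.

Localize at a prime $\mathfrak p$ of height one. The edges with label in $\mathfrak p$ are disjoint. By Lemma 5.1, $M_{\mathfrak p}$ is a sum of Verma modules and of the unique nonsplit extensions along these edges. The same lemma shows that $\mathbb V$ takes such an extension to $\{(z,z'):z\equiv z'\bmod\mathfrak p\}$. Since $\mathbb VM$ is free over $S$, it follows that $\mathbb VM$ is a $Z$-module.

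For $\nu\in[\mu,\lambda]$ not occurring in $M$, consider
$$\operatorname{Hom}(M,M(\nu)\otimes J)\to\operatorname{Hom}_Z(\mathbb VM,S_\nu\otimes J).$$
The local description shows that this map is bijective for $J=J^1$. Lemma 5.1 and induction on the flag show that it is injective for $J=J^2$. Hence it is bijective for $J=\mathbb K/S$. By (11) and its analogue for $Z$,
$$\operatorname{Ext}^1(M,M(\nu))\cong\operatorname{Ext}^1_Z(\mathbb VM,S_\nu).$$
Induction now gives $\mathbb V\mathbb P_j\cong N_j$ and $m_j'=m_j$. ∎

Write $\operatorname{ch}L(\lambda)=\sum_\mu a_{\mu\lambda}\operatorname{ch}M_0(\mu)$. In the range of Proposition 5.2, $a_{\mu\lambda}$ vanishes unless $\mu\preceq\lambda$. It is then determined by the multiplicities inside $[\mu,\lambda]$.

Regard labels as formal linear forms in the $y_i$ and $\pi$. Say that an interval has *complexity at most $C$* if it has at most $C$ vertices and, in some $\mathbb Z_{(p)}$-basis of the linear forms, all its labels have integer coordinates of absolute value at most $C$.

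**Proposition 5.3.** *For each $C$ there is $p_0$ with the following property. If $p>p_0$, $\lambda-\mu\not\ge p\delta$ and $[\mu,\lambda]$ has complexity at most $C$, then $a_{\mu\lambda}$ is the same in cases (cl) and (qu).*

*Proof.* There are finitely many labelled graphs to consider, including subintervals. Fix one. Carry out the construction of the $N_j$, with homogeneous generators, over the graded polynomial ring $\mathbb Q[\mathbf z]$ on the chosen basis.

This involves finitely many maps of finitely generated graded modules: those defining $Z$, the beginnings of free resolutions of the $N_j$, and the complexes computing $\operatorname{Ext}^1$. They are defined over some $\mathbb Z[1/k][\mathbf z]$. By generic freeness, we may enlarge $k$ so that all the modules, kernels and cokernels are free over $\mathbb Z[1/k]$. We may also arrange that the chosen generators give bases of $\operatorname{Ext}^1/(\mathbf z)\operatorname{Ext}^1$.

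Let $p\nmid k$. In case (qu), $S$ is flat over $\mathbb Z[1/k][\mathbf z]$. In case (cl), $S$ is flat over $\mathbb Z_p[\mathbf z]/(\pi-p)$. The element $\pi-p$ is a nonzerodivisor on any graded module without $p$-torsion, as one sees from lowest-degree terms. So both base changes preserve the construction, and they give the same numbers $m_j$. ∎

### 5.4. Proof of Theorem B

The dimension of $L_\zeta(\lambda)_\mu$ is the rank of the Shapovalov matrix on words in the $F_i$. Its entries lie in $\mathbb Z[\zeta]$, and modulo $1-\zeta$ it becomes the corresponding matrix for $L_p(\lambda)$. This proves the inequality.

**Part 1.** We may take $\lambda$ restricted. In degrees $\le N$, both characters are supported where $\operatorname{ht}(\lambda-\mu)=O(p)$, since this holds for the baby Verma module. It suffices to bound the complexity of $[\mu,\lambda]$ for these $\mu$.

Only the finitely many positive roots of degree $\le N$ occur on edges. All pairings and all $r$ in (7) are $O(p)$, so $m$ is bounded. Thus the labels are bounded.

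A chain has at most $N$ steps of positive degree. So each vertex has the form $w(\lambda+\rho)-\rho+p\eta$, with $w$ in a fixed finite subset of $W$ and $\eta\in Q$ bounded. Thus the number of vertices is bounded, and Proposition 5.3 applies.

**Part 2.** For large $p$ the weight $\lambda$ is restricted, so both characters are $W$-invariant. In degrees $<p$ they are therefore determined by the $a_{\mu\lambda}$ with $\mu$ dominant and $\deg(\lambda-\mu)<p$. We bound the complexity of these intervals. All constants below depend only on $\lambda$.

Shift all vertices by $\rho$, and write $\mathring\nu$ for the finite part of $\nu$. Then
$$|\nu|^2=|\mathring\nu|^2-2(\lambda+\rho,\delta)\deg(\lambda+\rho-\nu)+\text{const}.\tag{12}$$
Dominant weights of our level have bounded finite part. Take a descending chain from $\lambda+\rho$ to $\mu+\rho$.

*Every step has $m\ge0$.* Along the chain we maintain a decomposition $\nu=\nu'-p\eta$, with $\eta\in Q_+$ and $\nu'$ in the convex hull of $W(\lambda+\rho)$. Start with $\eta=0$. At a step $\nu\mapsto\nu-r\beta$, put $a'=\langle\nu',\beta^\vee\rangle$.

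- If $r\le a'$, replace $\nu'$ by $\nu'-r\beta$.
- If $r=a'+kp$ with $k>0$, replace $\nu'$ by $s_\beta\nu'$ and $\eta$ by $\eta+k\beta$.

At the end, $\nu'\le\lambda+\rho$ and $|\nu'|^2\le|\lambda+\rho|^2$. The degree bound forces $\deg\eta=0$, and (12) gives $|\mathring\nu'|=O(\sqrt p)$. Since $\mathring\mu$ is bounded, $\eta=0$ for large $p$. So the second alternative never occurred.

*The number of vertices is bounded.* A step lowers $|\nu|^2$ by $|\beta|^2rmp$. By (12) the total drop is $O(p)$. So boundedly many steps have $m>0$, and these have bounded $r$ and $m$.

A step with $m=0$ does not decrease $|\mathring\nu|$, again by (12). Since $\mathring\nu$ is bounded at the end, it is bounded throughout. Hence $r$ is bounded at every step. A vertex is determined by $\mathring\nu$ and $|\nu|^2$, and each of these takes boundedly many values.

*The labels are bounded.* Write $\beta^\vee=\mathring\beta^\vee+nc$ and $y_c=\langle y,c\rangle$. By (7), the label equals
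$$y_{\mathring\beta}+\big(r-\langle\mathring\nu,\mathring\beta^\vee\rangle\big)\frac{y_c}{\kappa}+m\Big(\pi+\frac{p\,y_c}{\kappa}\Big).$$
Its coordinates are bounded integers in the basis consisting of the $y_i$ $(i\ne0)$, $y_c/\kappa$ and $\pi+py_c/\kappa$.

Every edge of the interval lies on such a chain, so Proposition 5.3 applies. ∎

### 5.5. Proof of Corollary C

Here $\kappa=5$ and $\langle\lambda+\rho,\alpha_1^\vee\rangle=3$. Let $\mu\prec\lambda$ be dominant, with $D=\deg(\lambda-\mu)<p$. Put $j=\langle\mu+\rho,\alpha_1^\vee\rangle\in\{1,3\}$. Along any chain from $\lambda$ to $\mu$, the norm computation above gives
$$\frac{9-j^2}{4}+5D=p\sum rm,\qquad\text{with all }m\ge0 .$$

For $j=3$ this is impossible, because $0<D<p$. For $j=1$ and $p\equiv2\pmod5$, it forces $\sum rm=1$ and $D=(p-2)/5$.

So one step has $r=m=1$ and all the others are reflections. A descending reflection cannot end at a dominant weight, so the step with $r=m=1$ is the last. Its root satisfies $\langle\mu+\rho,\beta^\vee\rangle=p-1$. This forces $\beta=\alpha_1+D\delta=\lambda-\mu$.

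Thus $[\mu,\lambda]$ is a single edge, and Proposition 5.2 gives $a_{\mu\lambda}=-1$. ∎
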